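\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\aco}{aco}

\begin{document}

\title{\textbf{The Optimal Exponent in Couplings and Strong Approximations to Empirical Processes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We characterize, up to a factor $n^{o(1)}$, the smallest error of strong Gaussian approximation for every empirical process indexed by a bounded class with polynomial entropy, under every law. It is the amount by which expected suprema over subsets of the absolutely convex hull can exceed their Gaussian counterparts. In particular, couplings and strong approximations always have the same optimal exponent. The proof rests on a new coupling for sums of subgaussian vectors, which also gives the rate $\sqrt{d/n}\,\log n$ in the Wasserstein central limit theorem for every isotropic subgaussian law on $\R^d$. As an application we find the exact exponent for time dependent empirical processes based on fractional Brownian motions and their integrals.
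\end{abstract}

\section{Introduction}

This paper asks how closely a given empirical process can be approximated by Gaussian processes. We determine the exponent of the best rate for every bounded class of functions with polynomial entropy and every law of the observations.

Our starting point is the work of Kevei and Mason \cite{KM} on the time dependent empirical processes of Kuelbs, Kurtz and Zinn \cite{KKZ}. For fractional Brownian motions with Hurst index $H$ they obtained a coupling at the rate $n^{-1/(12+10/H)}$, up to logarithms, and strong approximations at any rate $n^{-\tau}$ with $\tau<1/(26+20/H)$. They did not expect these rates to be sharp, and they observed how seldom a rate of strong approximation is known to be.

The model for such results is due to Koml\'os, Major and Tusn\'ady \cite{KMT}. The uniform empirical process $\alpha_n$ on $[0,1]$ can be constructed together with Brownian bridges $B_n$, or with independent Brownian bridges $B_i'$, so that almost surely
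\begin{equation}\label{kmt}
\|\alpha_n-B_n\|_\infty=O\Big(\frac{\log n}{\sqrt n}\Big),\qquad\text{respectively}\qquad
\Big\|\alpha_n-\frac1{\sqrt n}\sum_{i=1}^nB_i'\Big\|_\infty=O\Big(\frac{(\log n)^2}{\sqrt n}\Big).
\end{equation}
The first statement is a coupling and the second a strong approximation. In both the exponent $1/2$ is optimal.

For general classes there are two main methods. Dudley and Philipp \cite{DP} and Berthet and Mason \cite{BM} apply a finite dimensional coupling on a grid. This needs only an entropy bound, but the exponents are small, and they drop again when blocking turns the coupling into a strong approximation. The dyadic constructions of Massart \cite{Ma}, Rio \cite{Rio} and Koltchinskii \cite{Ko} do much better, but need geometric structure. Matching lower bounds are known for special classes, notably Euclidean balls (Beck \cite{Beck}). See \cite{CMU} for a recent account. For the distribution of a single maximum, rates near $n^{-1/2}$ now hold under arbitrary correlations \cite{CCKK,LM}, but such results do not couple the processes.

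There is one obvious restriction on any coupling. If $\alpha_n$ is within $\delta$ of its Gaussian limit $\mathbb G$ in mean, uniformly over $\F$, then
\begin{equation}\label{nec}
E\|\alpha_n\|_\G\le E\|\mathbb G\|_\G+\delta
\end{equation}
for every subset $\G$ of the absolutely convex hull of $\F$. Our main result, Theorem \ref{th1}, says that on the scale of powers of $n$ \emph{there is no other restriction}. The one-sided maximal inequalities (\ref{nec}), even with a large constant in front of the Gaussian term, imply a strong approximation with the same exponent.

The main tool is a coupling for sums of subgaussian vectors whose error in a fixed direction involves no power of the dimension. It also gives a nearly optimal Wasserstein central limit theorem for all subgaussian laws (Theorem \ref{th2}). Finally we return to time dependent empirical processes. For inputs of smoothness $H$ the optimal exponent is $1/2$ when $H<1$ and $H/(4H-2)$ when $H>1$ (Theorem \ref{th3}). Thus smoother inputs are harder to approximate, although their entropy is no larger.

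Section \ref{s2} contains the statements, and Sections \ref{s3} and \ref{s4} the proofs. The known inequalities that we use are listed in the Appendix.

\section{Coupling and strong approximation to a general empirical process}\label{s2}

\subsection{The empirical process and two errors}

Let $X_1,X_2,\dots$ be i.i.d.\ with law $P$ on a Polish space, and let $\F$ be a countable class of measurable functions with values in $[0,1]$. Put
\[
S_n(f)=\sum_{i=1}^n\big(f(X_i)-Pf\big),\qquad Z_n(f)=\sum_{i=1}^n\mathbb G_i(f),
\]
where the $\mathbb G_i$ are independent centered Gaussian processes with covariance $Pfg-Pf\,Pg$. Thus $\alpha_n=S_n/\sqrt n$. We write $\|\cdot\|_\G$ for the supremum norm over $\G$, and $\aco\F$ for the set of finite sums $\sum c_jf_j$ with $f_j\in\F$ and $\sum|c_j|\le1$.

We say that $\F$ has \emph{polynomial entropy} if, for some constants $A$ and $v$, one of the following bounds on bracketing or covering numbers holds for all $0<u\le1$:
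\[
N_{[\,]}(u,\F,L_2(P))\le Au^{-v},\qquad\text{or}\qquad \sup_QN(u,\F,L_2(Q))\le Au^{-v}.
\]
This covers all Vapnik--Chervonenkis classes, as well as the indicators that define the time dependent empirical process of \cite{KM}. We shall compare
\[
R_n=\inf E\max_{m\le n}\|S_m-Z_m\|_\F\qquad\text{and}\qquad
\Delta_n=\max_{m\le n}\,\sup_{\G}\big(E\|S_m\|_\G-E\|Z_m\|_\G\big).
\]
The infimum is over all joint constructions of $(X_i)$ and $(\mathbb G_i)$, and the supremum is over finite $\G\subset\aco\F$. No coupling enters the definition of $\Delta_n$.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_q$ for the $L_q$ norm of a random variable, $\preceq$ for the positive semidefinite order and $\mathcal W_2$ for the quadratic Wasserstein distance. A random vector $U$ is \emph{$K$-subgaussian relative to} a centered Gaussian vector $G$ if
\[
Ee^{\ip\theta U}\le\exp\big(K^2E\ip\theta G^2/2\big)\qquad\text{for all }\theta .
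\]
Then $EU=0$ and $\Cov U\preceq K^2\Cov G$. By H\"older's inequality the best constant $K$ is subadditive in $U$. If $G$ is standard normal we simply say \emph{$K$-subgaussian}. Constants $C$ and $c$ may change from line to line, and are absolute unless stated otherwise.

\subsection{The main coupling and strong approximation results}

We begin with the coupling for subgaussian sums.

\begin{proposition}\label{p1}
Let $U,U_1,\dots,U_N$ be i.i.d.\ in $\R^d$, and let $\zeta$ be an independent standard normal vector. Let $K\ge1$, $s\ge36K^2N$ and $W=U_1+\dots+U_N+\sqrt s\,\zeta$. Let $W'$ be centered Gaussian with the covariance of $W$.

\textup{(a)} If $U$ is $K$-subgaussian, then $\mathcal W_2(W,W')\le C(E|U|^2)^{1/2}$.

\textup{(b)} Suppose that $U=G+D$, where $G$ is standard normal and $D$ is $K$-subgaussian, with arbitrary dependence between them. For every $q\ge2$ and $0<\varepsilon\le1$ there is a coupling such that, for all $\theta\in\R^d$,
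\[
\|\ip\theta{W-W'}\|_q\le Cq^3\log^2(2qKNd/\varepsilon)\,\|\ip\theta D\|_q+\varepsilon|\theta| .
\]
\end{proposition}

Part (b) says that the smoothed sum is about as close to Gaussian as a single summand is. Iterating it gives the following finite dimensional strong approximation.

\begin{proposition}\label{p2}
Let $S_m$ be the partial sums of i.i.d.\ centered random vectors in $[-1,1]^p$, and $Z_m$ those of i.i.d.\ centered Gaussian vectors with the same covariance. Let $n\ge2$ and $K,r\ge1$. Assume that
\begin{equation}\label{hyp}
E\N(S_m)\le K\,E\N(Z_m)+r
\end{equation}
for all $m\le n$ and all seminorms $\N\le\|\cdot\|_\infty$ on $\R^p$. Then the two sequences can be constructed so that, with $\lambda=K\log(4np)$,
\[
E\max_{m\le n}\|S_m-Z_m\|_\infty\le r\,\lambda^C\exp\big(C\sqrt{\log n\,\log\lambda}\big).
\]
\end{proposition}

This leads to our main theorem.

\begin{theorem}\label{th1}
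Let $\F$ have polynomial entropy. With $C$ depending only on $A$ and $v$,
\begin{equation}\label{two}
\Delta_n\le R_n\le e^{C\sqrt{\log n\,\log\log n}}\,(1+\Delta_n),\qquad n\ge3 .
\end{equation}
Moreover, for each $\beta\ge0$ the following are equivalent.
\begin{enumerate}
\item[\textup{(i)}] For every $\varepsilon>0$ there are couplings of $S_n$ and $Z_n$, one for each $n$, with $\|S_n-Z_n\|_\F=O_P(n^{\beta+\varepsilon})$.
\item[\textup{(ii)}] The sequences $(X_i)$ and $(\mathbb G_i)$ can be constructed on one probability space so that $\max_{m\le n}\|S_m-Z_m\|_\F=O(n^{\beta+\varepsilon})$ a.s., for every $\varepsilon>0$.
\item[\textup{(iii)}] For every $\varepsilon>0$ there is a $C_\varepsilon$ such that, for all $n$ and all finite $\G\subset\aco\F$,
\[
E\|S_n\|_\G\le C_\varepsilon n^\varepsilon\big(E\|Z_n\|_\G+n^\beta\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The agreement of the two exponents in (\ref{kmt}) is therefore a general fact, and the loss caused by blocking in \cite{BM,KM} can always be avoided. The factor in (\ref{two}) is $n^{o(1)}$ but exceeds every power of $\log n$, so the theorem does not identify logarithmic terms. We do not know whether it can be reduced to a power of $\log n$.
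\end{remark}

\begin{remark}
The optimal exponent does not change if $P$ is replaced by any $P'$ with $a^{-1}\le dP'/dP\le a$, however irregular the density. Indeed, variances under the two laws agree within the factor $a$, so the Gaussian terms in (iii) are comparable. Also, a sample of size $\lceil an\rceil$ from either law can be made to contain a sample of size $n$ from the other with probability at least $1/2$. This compares the left sides by symmetrization.
\end{remark}

Proposition \ref{p1}(a) has a consequence of independent interest.

\begin{theorem}\label{th2}
Let $U_1,U_2,\dots$ be i.i.d.\ and $K$-subgaussian in $\R^d$, with identity covariance, and let $\zeta$ be standard normal. Then
\[
\mathcal W_2\Big(\frac{U_1+\dots+U_n}{\sqrt n},\,\zeta\Big)\le CK^2\sqrt{\frac dn}\,\log(2n).
\]
\end{theorem}

\begin{remark}
Vectors of independent signs show that $\sqrt{d/n}$ cannot be improved. The general bounds of Zhai \cite{Zh}, Eldan, Mikulincer and Zhai \cite{EMZ} and Bonis \cite{Bo} are at best of order $d/\sqrt n$ for isotropic vectors, which improves on the trivial bound only if $n>d$. The order $\sqrt{d/n}$ was obtained by Courtade, Fathi and Pananjady \cite{CFP} under a Poincar\'e inequality. Theorem \ref{th2} assumes only a tail bound for linear functionals, and it allows discrete laws.
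\end{remark}

\subsection{Comments on the proofs}

A Stein kernel controls the Wasserstein distance to the Gaussian law \cite{LNP,CFP}, but a subgaussian vector need not have one. We observe the vector in Gaussian noise and resample it from the posterior distribution. This is the Markov chain used for log-concave sampling in \cite{LST}. The difference between the vector and its resampled mean does have a kernel, by the Gaussian covariance identity as used in \cite{Ch}. The resampled mean is again subgaussian, and it is smaller, because the noisy observation carries little information. We run this operation as a flow and replace the lost variance by Gaussian noise.

For Proposition \ref{p2}, a minimax argument modeled on that of Dadush, Garg, Lovett and Nikolov \cite{DGLN} turns (\ref{hyp}) into a decomposition of $S_m$ as a subgaussian vector plus an error of size about $r$. We then induct on the length of the sample. The induction hypothesis supplies the vector $G$ of Proposition \ref{p1}(b). As in \cite{Zh}, the summands already replaced by Gaussian ones supply the smoothing.

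\subsection{Application to time dependent empirical processes}

Let $H>0$ not be an integer. Let $B$ be the $\lfloor H\rfloor$-fold integral, starting from $0$, of a fractional Brownian motion with Hurst index $H-\lfloor H\rfloor$. Fix $0<\gamma<T$, let $B_1,B_2,\dots$ be i.i.d.\ copies of $B$, and put
\[
v_n(t,x)=\frac1{\sqrt n}\sum_{i=1}^n\big(1\{B_i(t)\le x\}-P\{B(t)\le x\}\big),\qquad (t,x)\in\mathcal T=[\gamma,T]\times\R .
\]
For $H<1$ this is the process of \cite{KM}. Let $G$ be the continuous centered Gaussian process with the same covariance.

\begin{theorem}\label{th3}
Let $\tau(H)=1/2$ for $H<1$ and $\tau(H)=H/(4H-2)$ for $H>1$. One can construct $(B_i)$ and independent copies $G_i$ of $G$ so that, for every $\varepsilon>0$,
\[
\Big\|v_n-\frac1{\sqrt n}\sum_{i=1}^nG_i\Big\|_{\mathcal T}=O\big(n^{-\tau(H)+\varepsilon}\big)\quad\text{a.s.}
\]
For no $\varepsilon>0$ can the $v_n$ be coupled with copies of $G$ with uniform error $O_P(n^{-\tau(H)-\varepsilon})$.
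\end{theorem}

\section{Proofs of Propositions \ref{p1} and \ref{p2}}\label{s3}

Couplings with a common marginal are joined by Lemma A1 of Berkes and Philipp \cite{BP}, without further mention.

\subsection{A resampling operator}

Let $(\Omega,\mu)$ be a finite probability space with positive atoms. Let $\omega$ have law $\mu$, let $\zeta$ be an independent standard normal vector, and put $\sigma=4K$. Given $w:\Omega\to\R^d$, set $Y=w(\omega)+\sigma\zeta$. For a function $\eta$ on $\Omega$ define
\[
\hat\eta(y)=E(\eta(\omega)\mid Y=y),\qquad \T_w\eta(\omega)=E(\hat\eta(Y)\mid\omega).
\]
Then $\T_w$ is a stochastic matrix that preserves $\mu$. By Bayes' formula and dominated convergence it is continuous in $w$.

\begin{lemma}\label{l1}
Let $\eta:\Omega\to\R^d$ and $\xi=\eta-\T_w\eta$. There is a bounded random matrix $\tau=\tau(\omega,\zeta)$ such that
\[
E\big(\xi(\omega)F(Y)\big)=E\big(\tau\nabla F(Y)\big)
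\]
for every real $C^1$ function $F$ with bounded gradient, and
\begin{equation}\label{tau}
\big\|\,|\tau^\top\theta|\,\big\|_q\le\tfrac\pi2\,\sigma\,\|\ip\theta\eta\|_q,\qquad \theta\in\R^d,\ q\ge2 .
\end{equation}
In particular $E\tau=E\,\xi w^\top$.
\end{lemma}

\begin{proof}
We have $E(\xi F(Y))=E((\hat\eta(Y)-\T_w\eta(\omega))F(Y))$, which is the mean of the conditional covariance of $\hat\eta(Y)$ and $F(Y)$ given $\omega$. By the covariance identity (\ref{cov}) we may therefore take
\[
\tau=\sigma\int_0^1E'\Big[\hat\eta\big(w(\omega)+\sigma\rho\zeta+\sigma\sqrt{1-\rho^2}\,\zeta'\big)\,\zeta'^\top\Big]\frac{d\rho}{\sqrt{1-\rho^2}},
\]
where $E'$ integrates an independent copy $\zeta'$ of $\zeta$. Bessel's inequality gives $|E'(\chi\zeta')|\le(E'|\chi|^q)^{1/q}$ for scalar $\chi$. The argument of $\hat\eta$ has the law of $Y$, so (\ref{tau}) follows from the inequalities of Minkowski and Jensen. Linear $F$ give the last assertion.
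\end{proof}

\begin{lemma}\label{l2}
Let $D:\Omega\to\R^d$ be $K$-subgaussian.

\textup{(a)} $E|\T_DD|^2\le\frac1{16}E|D|^2$.

\textup{(b)} Let $k\ge1$ and $g(\omega)=E(G\mid\omega)$, where $G$ is standard normal and $E|G-g|^2\le8^{-k}$. Then
\[
E|\T_{g+D}^kD|^2\le\tfrac17E|D|^2+3K^2d\,8^{-k}.
\]
\end{lemma}

\begin{proof}
Let $w=D$ in (a) and $w=g+D$ in (b). Consider the stationary Markov chain $\omega_0,Y_0,\omega_1,Y_1,\dots$, in which $Y_j$ is a noisy observation of $w(\omega_j)$ as above and $\omega_{j+1}$ is drawn from the posterior given $Y_j$. Let $I_j=I(\omega_0;\omega_j)$ be the mutual information. Since $\T_w^jD(\omega_0)=E(D(\omega_j)\mid\omega_0)$, inequalities (\ref{mean}) and (\ref{conv}) give
\begin{equation}\label{info}
E|\T_w^jD|^2\le2K^2I_j,\qquad I_1\le I(\omega_0;Y_0)\le\frac{E|w|^2}{2\sigma^2}.
\end{equation}
This proves (a).

In (b) we have $E|w|^2\le4K^2d$, so $I_1\le d/8$. Given the chain, draw $G_j$ from the law of $G$ conditioned on $\omega=\omega_j$. Then $G_j$ has the standard normal law $\gamma_d$, and $I(\omega_0;G_j)\le I_j$. By orthogonality, $E|w(\omega_j)-G_j|^2\le\delta:=E|D|^2+8^{-k}$. Using (\ref{conv}) and then Talagrand's inequality (\ref{T2}), we get
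\begin{align*}
I_{j+1}\le I(\omega_0;Y_j)&\le E\KL\big(\mathcal L(Y_j\mid\omega_0)\,\big\|\,N(0,(1+\sigma^2)I)\big)\\
&\le\frac1{2\sigma^2}E\,\mathcal W_2^2\big(\mathcal L(w(\omega_j)\mid\omega_0),\gamma_d\big)\\
&\le\frac1{\sigma^2}\Big(\delta+E\,\mathcal W_2^2\big(\mathcal L(G_j\mid\omega_0),\gamma_d\big)\Big)\le\frac{\delta+2I_j}{16K^2}.
\end{align*}
Hence $I_k\le8^{-k}d+\delta/(14K^2)$, and (\ref{info}) gives (b).
\end{proof}

\subsection{A flow that preserves the covariance}

Let $\Lambda=\Cov W\succeq sI$, with $W$ as in Proposition \ref{p1}. For a centered vector $V$ with $\Cov V\preceq4K^2I$, let $\nu(V)$ be the law of the sum of $N$ independent copies of $V$ and an independent centered Gaussian vector with covariance
\begin{equation}\label{room}
\Lambda-N\Cov V\succeq32K^2NI=2\sigma^2NI .
\end{equation}
Thus $\nu(U)$ is the law of $W$, and $\nu(V)$ is the law of $W'$ whenever $V$ is Gaussian or zero.

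If two such vectors satisfy $\|\,|V-V'|\,\|_q\le\delta\le1$, their covariances differ by at most $4K\delta$ in operator norm. Since $\|A^{1/2}-A'^{1/2}\|\le\|A-A'\|^{1/2}$ for positive semidefinite matrices, $\nu(V)$ and $\nu(V')$ have a coupling $(\Xi,\Xi')$ with
\begin{equation}\label{end}
\|\ip\theta{\Xi-\Xi'}\|_q\le CN\sqrt{qK\delta}\,|\theta| .
\end{equation}

\begin{lemma}\label{l3}
Let $g:\Omega\to\R^d$ be centered with $\Cov g\preceq I$, let $D_0:\Omega\to\R^d$ be $K$-subgaussian, and let $k\ge1$. The equation
\begin{equation}\label{ode}
\frac d{du}D_u=-(I-\T_{g+D_u}^k)D_u,\qquad u\ge0,
\end{equation}
has a solution such that each $D_u$ is $K$-subgaussian and $\|\ip\theta{D_u}\|_q\le\|\ip\theta{D_0}\|_q$. For each $t>0$ the laws $\nu(g+D_0)$ and $\nu(g+D_t)$ have a coupling $(\Xi_0,\Xi_t)$ with
\begin{equation}\label{len}
\|\ip\theta{\Xi_t-\Xi_0}\|_q\le Cqk\int_0^t\|\ip\theta{D_u}\|_q\,du,\qquad\theta\in\R^d,\ q\ge2 .
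\end{equation}
\end{lemma}

\begin{proof}
The matrix equation $\dot M_u=(\T_{g+M_uD_0}^k-I)M_u$, $M_0=I$, has a continuous right side of linear growth, and so has a global solution. Each $\T^k-I$ generates a Markov chain preserving $\mu$. Hence $M_u$ is stochastic and preserves $\mu$. Put $D_u=M_uD_0$. The first assertion follows from Jensen's inequality.

Write $w_u=g+D_u$ and $\T=\T_{w_u}$. Then $\Cov w_u\preceq4K^2I$, and $\dot w_u=-\xi_u$, where
\[
\xi_u=(I-\T)\eta_u,\qquad\eta_u=(I+\T+\dots+\T^{k-1})D_u,\qquad\|\ip\theta{\eta_u}\|_q\le k\|\ip\theta{D_u}\|_q .
\]
Let $\tau_u$ be the corresponding matrix from Lemma \ref{l1}. By (\ref{room}), $\nu(w_u)$ is the law of
\[
W_u=\sum_{i=1}^N\big(w_u(\omega_i)+\sigma\zeta_i\big)+\sigma\sqrt N\,\zeta_0+\zeta_u^*,
\]
where the $\omega_i$ have law $\mu$, the $\zeta_i$ are standard normal, $\zeta_u^*$ is Gaussian, and all are independent. The covariance $\Lambda-N\Cov w_u$ of the whole Gaussian part has derivative $N(E\tau_u+E\tau_u^\top)$. So for $f\in C_c^\infty(\R^d)$,
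\[
\frac d{du}Ef(W_u)=-\sum_{i=1}^NE\ip{\xi_u(\omega_i)}{\nabla f(W_u)}+N\,E\ip{E\tau_u}{\nabla^2f(W_u)} .
\]
Apply Lemma \ref{l1} to the $i$th term, conditionally on all variables except $(\omega_i,\zeta_i)$. Then integrate by parts in $\zeta_0$. With $A_u=\sum_i(\tau_u(\omega_i,\zeta_i)-E\tau_u)$ this yields
\begin{equation}\label{ce}
\frac d{du}Ef(W_u)=-E\ip{A_u}{\nabla^2f(W_u)}=E\ip{b_u(W_u)}{\nabla f(W_u)},
\end{equation}
where $b_u(y)=-(\sigma\sqrt N)^{-1}E(A_u\zeta_0\mid W_u=y)$. The matrix $A_u$ is a centered i.i.d.\ sum independent of $\zeta_0$. By (\ref{MZ}) and (\ref{tau}),
\[
\|\ip\theta{b_u(W_u)}\|_q\le\frac{\sqrt q}{\sigma\sqrt N}\,\big\|\,|A_u^\top\theta|\,\big\|_q\le Cqk\,\|\ip\theta{D_u}\|_q .
\]
Equation (\ref{ce}) is the continuity equation with velocity $b_u$. The superposition principle of Subsection \ref{a1} provides a process $\Xi_u$ with marginals $\nu(w_u)$ and $\Xi_t-\Xi_0=\int_0^tb_u(\Xi_u)\,du$. Minkowski's inequality gives (\ref{len}).
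\end{proof}

\subsection{Proof of Proposition \ref{p1}}

Take for $\Omega$ a finite partition of the space carrying $U$ in (a), or $(G,D)$ in (b). Conditional expectations on $\Omega$ can be made to approximate these vectors arbitrarily well in $L_q$. Along (\ref{ode}), the function $h(u)=E|D_u|^2$ satisfies
\begin{equation}\label{decay}
h'(u)=-2h(u)+2E\ip{D_u}{\T^kD_u}\le-h(u)+E|\T^kD_u|^2 .
\end{equation}

(a) Take $g=0$, $k=1$ and $D_0=E(U\mid\omega)$. Lemma \ref{l2}(a) and (\ref{decay}) give $h(u)\le e^{-15u/16}E|U|^2$. Use (\ref{len}) with $q=2$ for an orthonormal basis. By Minkowski's inequality,
\[
\mathcal W_2(\nu(D_0),\nu(D_t))\le C\int_0^t\sqrt{h(u)}\,du\le C(E|U|^2)^{1/2}.
\]
Now let $t\to\infty$ and refine the partition, using (\ref{end}) at both ends.

(b) Take $g=E(G\mid\omega)$ and $D_0=E(D\mid\omega)$, with $\|\,|G-g|\,\|_q+\|\,|D-D_0|\,\|_q\le8^{-k}$. Run the flow until time $t=k$. Lemma \ref{l2}(b) and (\ref{decay}) give $h(k)\le5K^2d\,2^{-k}$. As $D_k$ is $K$-subgaussian, $\|\,|D_k|\,\|_{2q-2}\le CK\sqrt{qd}$. By the Cauchy--Schwarz inequality,
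\[
\big\|\,|D_k|\,\big\|_q\le CK\sqrt{qd}\;2^{-k/(2q)} .
\]
Choose $k=\lceil C'q\log(2qKNd/\varepsilon)\rceil$ with $C'$ large. Then (\ref{end}) couples $\nu(U)$ with $\nu(g+D_0)$, and $\nu(g+D_k)$ with $\nu(G)$, each with error at most $\varepsilon|\theta|/2$. By (\ref{len}) the step between them costs at most $Cqk^2\|\ip\theta D\|_q$. \hfill$\square$

\subsection{A subgaussian decomposition}

For the rest of this section assume the hypotheses of Proposition \ref{p2}, and let $q=\log(4np)$. For random vectors of any dimension put
\[
[V]=\max_j\|V_j\|_q,\qquad d_q(V,V')=\inf\,[V-V'],
\]
the infimum being over couplings. The distance $d_q$ satisfies the triangle inequality. It does not increase when the same independent vector is added to both arguments.

\begin{lemma}\label{l4}
For each $m\le n$ there is a function $U$ of $S_m$ which is $\lambda^C$-subgaussian relative to $Z_m$ and satisfies $[S_m-U]\le\lambda^Cr$.
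\end{lemma}

\begin{proof}
Let $\pi$ be a finitely supported probability measure on $\Theta=\{\theta:E\ip\theta{Z_m}^2\le1\}$, and put
\[
\Psi_\pi(x)=\int\exp\big(\ip\theta x^2/4\big)\,\pi(d\theta).
\]
This function is even and convex, $\Psi_\pi\ge\Psi_\pi(0)=1$, and $E\Psi_\pi(Z_m)\le\sqrt2$. Let $\N_0$ be the seminorm with unit ball $\{\Psi_\pi\le2\}$. Convexity along rays gives $\N_0\le\Psi_\pi$. The seminorm
\[
\N(x)=\inf_y\big\{(r/K)\,\N_0(y)+\|x-y\|_\infty\big\}
\]
is at most $\|x\|_\infty$, and $E\N(Z_m)\le\sqrt2\,r/K$. So (\ref{hyp}) gives $E\N(S_m)\le3r$. By (\ref{HJ}) and Markov's inequality, with $L=Cq\log(2n)$,
\[
P\{\N(S_m)\ge Lr\}\le(2n)^{-q}.
\]
On this event set $V=0$. Off it choose $V$, measurably from a countable dense set, with $\N_0(V)\le KL$ and $\|S_m-V\|_\infty\le Lr$. Then $\Psi_\pi(V/(KL))\le2$. Moreover $V$ belongs to the set $\mathcal V$ of functions of $S_m$ that satisfy
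\[
\|V\|_\infty\le n+Lr\ \text{ a.s.},\qquad[S_m-V]\le2Lr .
\]

The set $\mathcal V$ does not depend on $\pi$, and is convex and weakly compact in $L_2$. The quantity $E\Psi_\pi(V/(KL))$ is affine in $\pi$, and convex and weakly lower semicontinuous in $V$. By the minimax theorem a single $V\in\mathcal V$ makes it at most $2$ for all $\pi$. That is,
\[
E\exp\big(\ip\theta V^2/(2KL)^2\big)\le2\qquad\text{for all }\theta\in\Theta .
\]
Hence $U=V-EV$ is $CKL$-subgaussian relative to $Z_m$. Since $ES_m=0$, we have $[S_m-U]\le4Lr$.
\end{proof}

We need the same statement for the paths $\mathbf S_b=(S_1,\dots,S_b)$ and $\mathbf Z_b=(Z_1,\dots,Z_b)$, regarded as vectors in $\R^{pb}$.

\begin{lemma}\label{l5}
If $b=2^J\le n$, there is a function $\mathbf U$ of $\mathbf S_b$ which is $\lambda^C$-subgaussian relative to $\mathbf Z_b$ and satisfies $[\mathbf S_b-\mathbf U]\le\lambda^Cr$.
\end{lemma}

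\begin{proof}
For $0\le j\le J$ let $\mathbf S^{(j)}$ be the linear interpolation of the path between the multiples of $2^j$, and let $\mathbf S^{(J+1)}=0$. Let $s_j$ be the list of increments of the path over the dyadic intervals of length $2^j$. Then $\mathbf S^{(j)}-\mathbf S^{(j+1)}=L_js_j$ for a linear map $L_j$, so that $\mathbf S_b=\sum_jL_js_j$. Each row of $L_j$ has at most two nonzero entries, whose absolute values sum to at most $1$.

In the same way $\mathbf Z_b=\sum_jL_jz_j$. Here the terms are orthogonal, because $\mathbf Z^{(j)}=E(\mathbf Z_b\mid z_j)$. Thus $\Cov(L_jz_j)\preceq\Cov\mathbf Z_b$.

Apply Lemma \ref{l4} to each increment in $s_j$, and call the resulting list $u_j$. Its members are independent, so $u_j$ is $\lambda^C$-subgaussian relative to $z_j$. Therefore $L_ju_j$ is $\lambda^C$-subgaussian relative to $\mathbf Z_b$, and $[L_j(s_j-u_j)]\le\lambda^Cr$. Take $\mathbf U=\sum_jL_ju_j$ and note that $J+1\le C\lambda$.
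\end{proof}

\subsection{Proof of Proposition \ref{p2}}

Put $\rho(b)=d_q(\mathbf S_b,\mathbf Z_b)$. This is nondecreasing in $b$, and $\rho(1)\le1+\sqrt q$. Let $N$ be the least power of $2$ with $N\ge\exp\sqrt{\log n\log\lambda}$. Note that $\log N\le C\lambda$. We shall show that for every power of two $b\le n$,
\begin{equation}\label{rec}
\rho(Nb)\le\lambda^C\big(\rho(b)+Nr\big).
\end{equation}

\noindent\textbf{Step 1} Let $\mathbf S^1,\mathbf S^2,\dots$ be independent copies of $\mathbf S_b$, and put
\[
\delta(M)=d_q\big(\mathbf S^1+\dots+\mathbf S^M,\sqrt M\,\mathbf Z_b\big).
\]
Couple $\mathbf S_b$ and $\mathbf Z_b$ so that $[\mathbf S_b-\mathbf Z_b]\le\rho(b)+1$, and take $\mathbf U$ from Lemma \ref{l5}. Then $\mathbf D=\mathbf U-\mathbf Z_b$ is $K_1$-subgaussian relative to $\mathbf Z_b$, with $K_1=\lambda^C$, and $[\mathbf D]\le\rho(b)+\lambda^Cr$.

Write $\mathbf Z_b=AG$, where $G$ is standard normal in $\R^d$, $d\le pn$, and $A$ is injective. The vector $\mathbf D$ lies in the range of $A$, so $\mathbf D=AD$ with $D$ being $K_1$-subgaussian. Apply Proposition \ref{p1}(b) with $\varepsilon=1/n$, taking for $\theta$ the rows of $A$, whose norms are at most $\sqrt n$. If $36K_1^2M'\le M\le N$, we obtain
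\[
d_q\Big(\sqrt M\,\mathbf Z_b+\sum_{i\le M'}\mathbf U^i,\ \sqrt M\,\mathbf Z_b+\sqrt{M'}\,\widetilde{\mathbf U}\Big)\le\lambda^C(\rho(b)+r).
\]
Here the terms of each sum are independent, the $\mathbf U^i$ are copies of $\mathbf U$, and $\widetilde{\mathbf U}$ is Gaussian with the covariance of $\mathbf U$.

Replacing the $\mathbf U^i$ by $\mathbf S^i$ costs at most $M'\lambda^Cr$. A Gaussian pair with the covariance of $(\mathbf U,\mathbf S_b)$ shows that $d_q(\widetilde{\mathbf U},\mathbf Z_b)\le\sqrt q\,\lambda^Cr$. The triangle inequality now gives
\[
\delta(M+M')\le\delta(M)+\lambda^C(\rho(b)+Nr).
\]
For $M\le\lceil72K_1^2\rceil$ use the trivial bound $\delta(M)\le M\rho(b)$. From there each step can multiply $M$ by at least $1+1/(72K_1^2)$, so at most $CK_1^2\log N$ steps reach $N$. Hence $\delta(N)\le\lambda^C(\rho(b)+Nr)$.\smallskip

\noindent\textbf{Step 2} Split the first $Nb$ summands into $N$ groups according to the residue of their index modulo $N$. The partial sum paths of the groups are independent copies of $\mathbf S_b$, and their sum is $(S_{kN})_{k\le b}$. Also $(Z_{kN})_{k\le b}$ has the law of $\sqrt N\,\mathbf Z_b$. Step 1 couples these two vectors, and we extend the coupling to the full paths. For $kN\le m<(k+1)N$ we have $[S_m-S_{kN}]\le N$ and $[Z_m-Z_{kN}]\le\sqrt{qN}$. This proves (\ref{rec}).\smallskip

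Apply (\ref{rec}) for $b=1,N,\dots,N^{J-1}$, where $J=\lceil\log n/\log N\rceil\le1+\sqrt{\log n/\log\lambda}$. It gives
\[
\rho(n)\le\lambda^{CJ}Nr\le r\lambda^C\exp\big(C\sqrt{\log n\log\lambda}\big).
\]
The path has $np\le e^q$ coordinates, so $E\|\mathbf S_n-\mathbf Z_n\|_\infty\le e\,[\mathbf S_n-\mathbf Z_n]$. \hfill$\square$

\section{Proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}}\label{s4}

\subsection{Proof of Theorem \ref{th1}}\label{s41}

Constants here may depend on $A$ and $v$. Choose $\F_n\subset\F$ with $p\le Cn^v$ elements, and a map $\pi:\F\to\F_n$ with $\|f-\pi f\|_{L_2(P)}\le1/n$. The class $\mathcal H=\{f-\pi f:f\in\F\}$ satisfies a polynomial entropy bound of the same kind as $\F$. By (\ref{loc}),
\[
E\max_{m\le n}\|S_m\|_{\mathcal H}+E\max_{m\le n}\|Z_m\|_{\mathcal H}\le C\log n .
\]
So a coupling on $\F_n$ extends to $\F$ at the cost $C\log n$.

A seminorm $\N\le\|\cdot\|_\infty$ on $\R^{\F_n}$ is an increasing limit of maxima of $|\ip\theta x|$ over finite subsets of the unit ball of $\ell_1$. Hence an inequality for all finite $\G\subset\aco\F$ implies the corresponding inequality (\ref{hyp}). Proposition \ref{p2} with $K=1$ and $r=1+\Delta_n$ gives the upper bound in (\ref{two}). The lower bound holds because $\|S_m\|_\G\le\|Z_m\|_\G+\|S_m-Z_m\|_\F$.\smallskip

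(iii)$\Rightarrow$(ii). Proposition \ref{p2} with $K=C_\varepsilon n^\varepsilon$ and $r=C_\varepsilon n^{\beta+\varepsilon}$ gives $R_n=O(n^{\beta+C\sqrt\varepsilon})$ for $0<\varepsilon<1$. Thus $R_n\le n^{\beta+o(1)}$. Use independent, nearly optimal couplings on the blocks of indices $(2^{j-1},2^j]$, and let $e_j$ be the maximal error within the $j$th block. For every $\varepsilon>0$ the series $\sum_j2^{-j(\beta+\varepsilon)}e_j$ has finite mean. So $e_j=O(2^{j(\beta+\varepsilon)})$ a.s., and summing over the blocks gives (ii).\smallskip

(ii)$\Rightarrow$(i) is immediate.\smallskip

(i)$\Rightarrow$(iii). Choose $C_\varepsilon$ so that $P\{\|S_n-Z_n\|_\F>C_\varepsilon n^{\beta+\varepsilon}\}\le1/100$ for all $n$. By Markov's inequality,
\[
P\big\{\|S_n\|_\G>100\,E\|Z_n\|_\G+C_\varepsilon n^{\beta+\varepsilon}\big\}\le1/50 .
\]
Now (iii) follows from (\ref{HJ2}). \hfill$\square$

\subsection{Proof of Theorem \ref{th2}}

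Necessarily $K\ge1$. Let $\delta(M)=\mathcal W_2(U_1+\dots+U_M,\sqrt M\,\zeta)$. Proposition \ref{p1}(a) and the triangle inequality give $\delta(M+M')\le\delta(M)+C\sqrt d$ whenever $36K^2M'\le M$. For $M\le\lceil72K^2\rceil$ we have $\delta(M)\le\sqrt{2Md}\le CK\sqrt d$. From there at most $CK^2\log(2n)$ steps reach $n$. \hfill$\square$

\subsection{Proof of Theorem \ref{th3}}

Constants here may depend on $H$, $\gamma$ and $T$, and $n$ is large. Put $\beta=1/2-\tau(H)$.

Let $\F$ consist of the functions $g\mapsto1\{g(t)\le x\}$ with rational $(t,x)\in\mathcal T$. By continuity of the paths, the suprema in the theorem equal suprema over $\F$. The class has polynomial bracketing entropy. Indeed, the densities of the $B(t)$ are uniformly bounded with Gaussian tails, and on an interval of length $\delta$ the path oscillates by at most $\delta^{(H\wedge1)/2}$ outside probability $C\delta$. So we can bracket by the indicators that its maximum, or its minimum, over such an interval lies below a point of a grid.\smallskip

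\noindent\textbf{Step 1: a decomposition into scales.} Take a smooth nonzero $\psi\ge0$ supported in $(-1,1)$, and a white noise $\mathsf W$ on $\R\times(0,\infty)$. After normalizing $\psi$ we may write
\[
B(t)=\iint a^{H-1}\Big[\psi\Big(\frac{t-s}a\Big)-\sum_{0\le l<H}\frac{(t/a)^l}{l!}\psi^{(l)}\Big(-\frac sa\Big)\Big]\,\mathsf W(ds,da).
\]
To see this, note that the right side and its derivatives up to order $\lfloor H\rfloor$ vanish at $0$. The last of these is Gaussian, has stationary increments, and is self-similar with index $H-\lfloor H\rfloor$.

Let $a_0=\min(1,\gamma/2)$. On $[\gamma,T]$ we have $B=B^0+B^1$, where
\[
B^1(t)=\int_0^{a_0}\!\!\int a^{H-1}\psi\Big(\frac{t-s}a\Big)\,\mathsf W(ds,da).
\]
The Gaussian process $B^0$ has smooth paths. It is independent of $B^1$, since the two use disjoint parts of the noise. Let $B_{(a)}$ be $B^0$ plus the part of $B^1$ with scales in $(a,a_0)$. Then $B(t)-B_{(a)}(t)$ has variance $\sigma_a^2=ca^{2H}$. With $\Phi$ and $\varphi$ the standard normal distribution function and density,
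\[
M_a(t,x)=\Phi\big((x-B_{(a)}(t))/\sigma_a\big)
\]
is a martingale as $a$ decreases, closed by $M_0(t,x)=1\{B(t)\le x\}$.\smallskip

\noindent\textbf{Step 2: the upper bound.} Restrict all processes to the $p$ points of $\F_n$. We shall prove that for $m\le n$ and seminorms $\N\le\|\cdot\|_\infty$,
\begin{equation}\label{goal}
E\N(S_m)\le C\,E\N(Z_m)+Cn^\beta(\log n)^2 .
\end{equation}
The upper bound then follows from Proposition \ref{p2} as in Subsection \ref{s41}.

Let $a_*=n^{-1/H}$ if $H<1$, and $a_*=n^{-1/(2H-1)}$ if $H>1$. Put $\ell=\ell(a)=\min(a,a^H)$. Then $na_*^H=n^{2\beta}$, and $a/\ell\le n^{2\beta}$ for $a_*\le a\le a_0$. Split each summand into three orthogonal parts,
\[
(M_0-M_{a_*})+(M_{a_*}-M_{a_0})+(M_{a_0}-EM_{a_0}).
\]
The first is bounded by $1$ and has variance $EM_{a_*}(1-M_{a_*})\le Ca_*^H$. By Bernstein's inequality its contribution to (\ref{goal}) is at most $Cn^\beta\log n$.

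For the other two parts we use the Hilbert norms
\[
\|h\|_a^2=\frac1{\ell\sigma_a}\iint_{\mathcal T}\big(h^2+\ell^2(\partial_th)^2+\sigma_a^2(\partial_xh)^2+\ell^2\sigma_a^2(\partial_t\partial_xh)^2\big)\,dt\,dx .
\]
The one dimensional Sobolev inequality, applied in each variable, gives $\sup|h|\le C\|h\|_a$. So the reproducing kernel $Q_a$ of this norm, restricted to our $p$ points, has diagonal entries at most $C$. If a linear map $\mathsf A$ from a Hilbert space has norm at most $L$ into $\|\cdot\|_a$, its restriction to these points satisfies $\mathsf A\mathsf A^\top\preceq L^2Q_a$. We say that a bound holds \emph{with high probability} if, by enlarging its constant, the probability of failure can be made smaller than any prescribed power of $1/n$.

By It\^o's formula the martingale $M_a$ has quadratic covariation $\Gamma_a\,da/a$, where $\Gamma_a=\mathsf A_a\mathsf A_a^\top$ and, for $\vartheta\in L_2(\R)$,
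\[
\mathsf A_a\vartheta(t,x)=c\,\varphi\Big(\frac{x-B_{(a)}(t)}{\sigma_a}\Big)\tilde\vartheta(t),\qquad
\tilde\vartheta(t)=a^{-1/2}\int\psi\Big(\frac{t-s}a\Big)\vartheta(s)\,ds .
\]
Young's inequality gives $\int(\tilde\vartheta^2+a^2(\tilde\vartheta')^2)\,dt\le Ca\int\vartheta^2$. Next, $\Var B_{(a)}'(t)\le C\max(1,a^{2H-2})\le C(\sigma_a/\ell)^2$ and $\Var B_{(a)}''(t)\le n^C$. By the inequalities of Dudley and Borell, $\sup_t|B_{(a)}'(t)|\le C\sqrt{\log n}\,\sigma_a/\ell$ with high probability. On this event
\[
\|\mathsf A_a\vartheta\|_a^2\le C\,\frac a\ell\,\log n\int\vartheta^2,\qquad\text{so that}\qquad\Gamma_a\preceq Cn^{2\beta}(\log n)\,Q_a .
\]
Apply the matrix Chernoff bound (\ref{MC}) to the copies $\Gamma_{a,i}$ of $\Gamma_a$. For each $a\in[a_*,a_0]$, with high probability,
\begin{equation}\label{dom}
\sum_{i\le m}\Gamma_{a,i}\preceq\bar\Gamma_a:=C\big(mE\Gamma_a+n^{2\beta}(\log n)^2Q_a\big).
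\end{equation}

Split the stochastic integral for the sum of the $m$ martingales according to whether (\ref{dom}) holds at $a$. By the It\^o isometry, the part where it fails has expected supremum norm at most $1$. To the other part add an integral against an independent Brownian motion that raises the quadratic covariation to exactly $\bar\Gamma_a\,da/a$. The result is Gaussian, and the added term is centered given the sample. By Jensen's inequality, the expected seminorm of that part is at most that of a Gaussian vector with covariance
\[
\int_{a_*}^{a_0}\bar\Gamma_a\frac{da}a\preceq C\Cov Z_m+Cn^{2\beta}(\log n)^2\int_{a_*}^{a_0}Q_a\frac{da}a .
\]
This is bounded by the right side of (\ref{goal}). (Comparing the covariation of a martingale embedding with its mean is the method of \cite{EMZ}.)

Finally let $h=M_{a_0}-EM_{a_0}$. Then $\|h\|_{a_0}\le C(1+\|B^0\|_{C^1})\le C\sqrt{\log n}$ with high probability. By (\ref{MC}), its copies satisfy $\sum_{i\le m}h_ih_i^\top\preceq C\Cov Z_m+C(\log n)^2Q_{a_0}$ with high probability. Symmetrization gives $E\N(\sum h_i)\le CE\N(\sum g_ih_i)$ with independent standard normal $g_i$. Conditioning on the $h_i$ completes the proof of (\ref{goal}).\smallskip

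\noindent\textbf{Step 3: the lower bound.} For $H<1$ it suffices to note that $S_n(T,0)\in\frac12\mathbb Z$, whereas $Z_n(T,0)$ is at distance at least $1/10$ from this lattice with probability tending to $3/5$.

For $H>1$ we use a counting argument in the spirit of \cite{Beck}. Fix a noninteger $H'\in(1,H)$ and a large integer $L$, and let $\kappa$ be large. Put $\chi_k(x)=e^{-x^2/2}\cos kx$ and
\[
V=\big(\chi_k(B(t))\big)_{t,k},\qquad t\in[\gamma,T]\cap(L/\kappa)\mathbb Z,\quad k\in[\kappa,2\kappa]\cap L\mathbb Z .
\]
This vector has dimension $d\asymp\kappa^2$.

We claim that $\Cov V\succeq cI$. The process $B^1$ is stationary, with a continuous positive spectral density proportional to $z\mapsto\int_0^{a_0}a^{2H}|\hat\psi(az)|^2da$. Integrating over $|z|\le1$ gives
\[
\Var(kB(t)-k'B(s))\ge c\big((k-k')^2+\kappa^2(t-s)^2\big),\qquad\Var(kB(t)+k'B(s))\ge c\kappa^2 .
\]
For $Y=(B(t),B(s))$, a Gaussian integral shows that $|E\exp(-|Y|^2/2+i\ip\theta Y)|\le\exp(-c\Var\ip\theta Y)$. Thus the diagonal entries of $\Cov V$ are at least $c$. The other entries of any row have absolute sum at most $Ce^{-cL^2}+C\kappa^2e^{-c\kappa^2}$. This proves the claim for large $L$ and $\kappa$.

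Let $\bar S=\sum_{i\le n}(V_i-EV)$. Its coordinates are $-\int\chi_k'(x)S_n(t,x)\,dx$. The same integrals of $Z_n$ form a Gaussian vector $\bar Z$ with covariance $n\Cov V$. Periodizing and using Bessel's inequality in $k$ for each $t$, we find that under any coupling
\begin{equation}\label{bes}
|\bar S-\bar Z|^2\le C\kappa^3\,\|S_n-Z_n\|_{\mathcal T}^2 .
\end{equation}

Let $\delta>0$ be a small constant. Outside probability $\delta^2$, the path $B$ lies in a fixed ball of the H\"older space $C^{H'}[\gamma,T]$. This ball splits into at most $\exp(C_\delta\kappa^{1/H'})$ cells of uniform diameter at most $\delta/\kappa$ \cite[Theorem 2.7.1]{VW}. Count its complement as one more cell. Since $|\chi_k'|\le3\kappa$, we have $E|V-E(V\mid\text{cell})|^2\le10\delta^2d$. By independence and Markov's inequality, with probability at least $3/4$ the sum $\bar S$ is within $7\delta\sqrt{nd}$ of a deterministic set with at most $\exp(C_\delta n\kappa^{1/H'})$ points.

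On the other hand, by the claim, $\bar Z$ falls in any given ball of radius $8\delta\sqrt{nd}$ with probability at most $(C\delta)^d\le e^{-2d}$. Take $\kappa=C'n^{H'/(2H'-1)}$, with $C'$ so large that $d\ge C_\delta n\kappa^{1/H'}$. Then $|\bar S-\bar Z|\ge\delta\sqrt{nd}$ with probability at least $1/2$. On this event (\ref{bes}) gives
\[
n^{-1/2}\|S_n-Z_n\|_{\mathcal T}\ge c\,\kappa^{-1/2}=c'\,n^{-H'/(4H'-2)} .
\]
Letting $H'$ increase to $H$ completes the proof. \hfill$\square$

\section{Appendix}

\subsection{Entropy and transportation}\label{a1}

Let $\KL$ denote relative entropy. If $D$ is $K$-subgaussian under $\mu$, the variational formula for $\KL$ gives
\begin{equation}\label{mean}
\Big|\int D\,d\mu'\Big|^2\le2K^2\KL(\mu'\|\mu).
\end{equation}
Joint convexity of $\KL$ gives
\begin{equation}\label{conv}
\KL\big(\mu*N(0,\sigma^2I)\,\big\|\,\mu'*N(0,\sigma^2I)\big)\le\mathcal W_2^2(\mu,\mu')/(2\sigma^2).
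\end{equation}
Talagrand's inequality \cite{Ta} states that
\begin{equation}\label{T2}
\mathcal W_2^2(\mu,\gamma_d)\le2\KL(\mu\|\gamma_d).
\end{equation}
We also use the data processing inequality, and the bound $I(\omega;Y)\le E\KL(\mathcal L(Y\mid\omega)\|\nu)$, valid for every law $\nu$.\smallskip

\noindent\textbf{Superposition principle} \cite[Theorem 8.2.1]{AGS}. \textit{Let $(\nu_u)_{0\le u\le t}$ be a weakly continuous family of laws on $\R^d$ solving $\partial_u\nu_u+\mathrm{div}(b_u\nu_u)=0$, where $b$ is Borel and $\int_0^t\int|b_u|^2d\nu_u\,du<\infty$. Then there is a process $\Xi_u$ with marginals $\nu_u$ whose paths are absolutely continuous and solve $\dot\Xi_u=b_u(\Xi_u)$.}

\subsection{The Gaussian covariance identity}

Let $\zeta$ and $\zeta'$ be independent standard normal vectors, let $\chi$ be bounded and measurable, and let $F$ be $C^1$ with bounded gradient. Then
\begin{equation}\label{cov}
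\Cov(\chi(\zeta),F(\zeta))=\int_0^1E\Big[\chi\big(\rho\zeta+\sqrt{1-\rho^2}\,\zeta'\big)\ip{\zeta'}{\nabla F(\zeta)}\Big]\frac{d\rho}{\sqrt{1-\rho^2}} .
\end{equation}
This is the usual interpolation formula (see \cite{Ch}) after an integration by parts in $\zeta'$.

\subsection{Inequalities for sums}

For i.i.d.\ vectors in Euclidean space and $q\ge2$, the Marcinkiewicz--Zygmund inequality reads
\begin{equation}\label{MZ}
\Big\|\,\Big|\sum_{i\le N}(V_i-EV_i)\Big|\,\Big\|_q\le C\sqrt{qN}\,\big\|\,|V_1|\,\big\|_q .
\end{equation}

Let $S=\sum_iV_i$ be a sum of independent centered vectors, and let $\N$ be a seminorm with $\N(V_i)\le1$. The inequalities of Hoffmann-J\o rgensen and Talagrand \cite[Theorem 6.20 and Proposition 6.8]{LT} give, for $t\ge2$ and $x>0$,
\begin{gather}
\|\N(S)\|_t\le Ct\,(E\N(S)+1),\label{HJ}\\
P\{\N(S)>x\}\le1/50\quad\Longrightarrow\quad E\N(S)\le C(x+1).\label{HJ2}
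\end{gather}

Let $\mathcal H$ be a countable class of functions bounded by $1$, with polynomial entropy and $Ph^2\le n^{-2}$ for all $h\in\mathcal H$. Then, for $n\ge2$ and with $C$ depending on the entropy constants,
\begin{equation}\label{loc}
E\max_{m\le n}\|S_m\|_{\mathcal H}+E\max_{m\le n}\|Z_m\|_{\mathcal H}\le C\log n .
\end{equation}
Symmetrization and L\'evy's inequality reduce this to $m=n$. The empirical term is then bounded by \cite[Lemma 19.36]{vdV} under bracketing entropy, and by \cite[Proposition 2.1]{GG} under uniform entropy. The Gaussian term is bounded by Dudley's entropy integral.

Let $\Gamma_1,\dots,\Gamma_m$ be i.i.d.\ integrable positive semidefinite $p\times p$ matrices, let $Q\succeq0$ be deterministic, and let $t\ge1$. Then
\begin{equation}\label{MC}
P\Big\{\sum_{i\le m}\Gamma_i\not\preceq e^2\,(mE\Gamma_1+tQ)\Big\}\le pe^{-t}+mP\{\Gamma_1\not\preceq Q\}.
\end{equation}
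This is the matrix Chernoff bound \cite[Theorem 1.1]{Tr} for the matrices $\Gamma_i1\{\Gamma_i\preceq Q\}$, conjugated by the inverse square root of $mE\Gamma_1+tQ$ on its range.

\end{document}
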